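\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\s}{\mathcal S}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Optimal Deviation Bounds for the 2D Coulomb Gas\\ with Arbitrary Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

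\begin{document}
\maketitle

\begin{abstract}
We prove a sub-Gaussian inequality for the linear statistics of a planar Coulomb gas of $N$ particles, valid at every temperature and with no assumption on the potential or on the support. Its variance is exactly that of the Gaussian free field, and its error term is of order $\log N$. Smooth linear statistics therefore never fluctuate by more than $O(\log N)$. This order is optimal: at every low enough fixed temperature we construct a continuous confining potential for which, along a subsequence, the gas polarizes spontaneously and the fluctuations have order $\log N$. The upper bound is obtained by exchanging particles between two independent gases on the Riemann sphere.
\end{abstract}

\section{Introduction and statement of the results}

The Coulomb gas on a closed set $\Delta\subset\C$, at inverse temperature $\beta>0$ and in the potential $V$, is the probability distribution
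\begin{equation}\label{plane}
\frac1{Z_N}\prod_{1\le i<j\le N}|x_i-x_j|^\beta\prod_{i=1}^Ne^{-NV(x_i)}dx_i
\end{equation}
on $\Delta^N$. For $\Delta=\R$ or $\C$ and $V$ continuous with enough growth, its empirical measure obeys a large deviation principle (LDP) in the scale $N^2$ \cite{BAG,HP}. By moving the gas to the Riemann sphere, Hardy \cite{H} showed that weak confinement suffices, and more general supports were treated in \cite{BLW}. For a linear statistic
\[
X_f=\sum_{i=1}^Nf(x_i),
\]
the LDP yields $X_f-\E X_f=o(N)$. We ask for the true size of this difference in the same generality.

Much is known when $V$ is regular. Concentration inequalities give the scale $\sqrt{N\log N}$ at every $\beta$ \cite{MMS,CHM}. For $\beta\le2$, Berman \cite{B} proved a sub-Gaussian inequality around the equilibrium measure with the sharp variance. Its error term depends on $V$: it is $o(N^2)$ for continuous potentials, $O(N\log N)$ when the Laplacian of $V$ is bounded above, and zero for the spherical ensemble. For $\beta=2$, determinantal methods also apply to general weights \cite{BD}. Finally, for smooth potentials with a regular droplet the fluctuations are of order one and converge to the Gaussian free field, see \cite{RV,AHM} for $\beta=2$ and \cite{LS,BBNY} for all $\beta$. The proofs for general $\beta$ move the particles along vector fields, and need several derivatives of $V$.

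We show that the answer without regularity is $\log N$. Let $\s\subset\R^3$ be a sphere of diameter $1$, and let $|z-w|$ denote the distance in $\R^3$. Given $N\ge2$ and \emph{any} finite positive measure $\nu$ on $\s$ whose support has at least $N$ points, consider the distribution
\begin{equation}\label{sphere}
\frac1{Z}\prod_{1\le i<j\le N}|z_i-z_j|^\beta\prod_{i=1}^N\nu(dz_i).
\end{equation}
This includes \eqref{plane}, see Section \ref{comp}. We write $X_f=\sum_i f(z_i)$, $\nabla^2$ for the Laplacian of $\s$, and $\D(f)=\int_\s|\nabla f|^2$. Integrals and norms on $\s$ refer to the area unless another measure is shown. We also need the extremal function of Christoffel type
\[
\Phi(z)=\sup\Big\{\Pi(z):\ \Pi=c\prod_{k=1}^{N-1}|\cdot-w_k|,\quad c\ge0,\ w_k\in\s,\quad \int\Pi^\beta d\nu\le1\Big\}.
\]

\begin{theorem}\label{main}
For every $\beta>0$ there is a constant $C_\beta$, independent of $N$ and $\nu$, with the following properties.
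\begin{itemize}
\item[{\rm(a)}] For every $f\in C^2(\s)$,
\[
\log\E\, e^{X_f-\E X_f}\le\frac{\D(f)}{4\pi\beta}+C_\beta\Big(1+\|\nabla^2f\|_1\log\big(N+\|\nabla^2f\|_\infty\big)\Big).
\]
\item[{\rm(b)}] There are random variables $\xi\in\R$ and $Y\ge0$, with $\p\big(Y\ge C_\beta(\log N+s)\big)\le e^{-s}$ for $s\ge0$, such that for all $z\in\s$
\[
\log\min_i|z-z_i|-Y\le\sum_{i=1}^N\log|z-z_i|-\log\Phi(z)-\xi\le0 .
\]
\end{itemize}
\end{theorem}

Part (a) is centered at the mean, since an arbitrary $\nu$ comes with no equilibrium measure. Part (b) locates the gas: its first consequence is the last bound below, where $m(f)=\frac N\pi\int f+\frac1{2\pi}\int\log\Phi\,\nabla^2f$.

\begin{corollary}\label{cor}
For every non-constant $f\in C^2(\s)$ there is $C=C(\beta,f)$ such that, for all $N$, $\nu$ and $s\ge0$,
\[
\p\big(|X_f-\E X_f|\ge C\log N+s\big)\le Ce^{-\pi\beta s^2/\D(f)},\qquad \operatorname{Var}X_f\le C(\log N)^2 .
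\]
Moreover, with probability at least $1-e^{-s}$,
\[
\sup_{\|\nabla^2f\|_\infty\le1}|X_f-m(f)|\le C_\beta(\log N+s).
\]
\end{corollary}

In view of the central limit theorems, one might expect the logarithm to be an artifact. It is not, even for a fixed temperature and a fixed potential covered by the classical LDP.

\begin{theorem}\label{sharp}
There exist $\beta_0,c>0$ and $f\in C_c^\infty(\C)$ with the following property. For every $\beta\ge\beta_0$ there are a continuous $V:\C\to\R$, with $V(x)\sim|x|^2$ at infinity, and a sequence $N\to\infty$ along which the gas \eqref{plane} on $\Delta=\C$ satisfies
\[
\p\big(|X_f-\E X_f|\ge c\log N\big)\longrightarrow1 .
\]
\end{theorem}

\begin{example}\textbf{(Quadratic potential)}
Let $\Delta=\C$ and $V(x)=|x|^2$. Let $g$ be smooth, small in $C^2$ and supported inside the droplet. Replacing $V$ by $V-g$ adds $-\nabla^2g/(2\pi\beta)$ to the equilibrium measure, so the LDP gives
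\[
N^{-2}\log\E\, e^{N(X_g-\E X_g)}\longrightarrow\D(g)/(4\pi\beta).
\]
Hence the constant $1/(4\pi\beta)$ in Theorem \ref{main} (a) is optimal for every $\beta$.
\end{example}

\begin{example}\textbf{(Irregular environments)}
Theorem \ref{main} covers the weakly confining potentials of \cite{H}, hard walls and singular droplets. It equally covers gases on lattices, curves or Cantor sets, and every realization of a random potential. All these data may depend on $N$.
\end{example}

\begin{remark}\textbf{(On the proofs)}
When two independent gases exchange a pair of particles, the measure $\nu$ cancels from the ratio of the densities. What remains is a product of residues of the quotient of the two characteristic polynomials and of its inverse. This is a two-sample form of the Lagrange interpolation identity used in \cite{CMMO,A}, whose one-sample form we use for part (b). The main step turns the resulting bound on residues into an inequality for the Dirichlet energy. Theorem \ref{sharp} rests on a multiscale Peierls argument, in the spirit of Fr\"ohlich and Spencer's work on the $1/r^2$ Ising chain \cite{FS}, and on Onsager's smearing of charges \cite{O}. No result of these papers is needed.
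\end{remark}

Theorem \ref{main} and its corollary are proved in Section \ref{upper}, and Theorem \ref{sharp} in Section \ref{lower}. Section \ref{gen} contains an extension and the questions we leave open. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\section{Proof of Theorem \ref{main}}\label{upper}

\subsection{Compactification}\label{comp}

The inverse stereographic projection $T:\C\to\s$ satisfies
\begin{equation}\label{metric}
|T(x)-T(y)|=\frac{|x-y|}{\sqrt{1+|x|^2}\sqrt{1+|y|^2}} .
\end{equation}
As in \cite{H}, it maps \eqref{plane} to \eqref{sphere}, with $\nu$ the image of $(1+|x|^2)^{\beta(N-1)/2}e^{-NV(x)}dx$. For continuous $V$, this measure is finite exactly when $Z_N$ is.

The sphere has area $\pi$, and $\nabla^2\log|\cdot-w|=2\pi\delta_w-2$. Thus for $\psi\in C^2(\s)$
\begin{equation}\label{green}
\psi(w)=\frac1\pi\int\psi+\frac1{2\pi}\int\log|\cdot-w|\,\nabla^2\psi ,
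\end{equation}
and in particular $\|\nabla\psi\|_\infty\le C\|\nabla^2\psi\|_\infty$. Let $d(z)$ be the distance from $z$ to a set of at most $2N$ points, and let $\Lambda\ge N$. Then $\int\log_+(\Lambda^{-2}/d)\le CN\Lambda^{-4}$, so that
\begin{equation}\label{logd}
\int|\nabla^2\psi|\log\frac1d\le2\|\nabla^2\psi\|_1\log\Lambda+C\Lambda^{-3}\|\nabla^2\psi\|_\infty .
\end{equation}

\subsection{Exchanging two particles}

Let $\psi\in C^2(\s)$, and let $x_1,\dots,x_N,y_1,\dots,y_N$ be distinct points of $\s$. Set
\[
r_j=\frac{\prod_k|y_j-x_k|}{\prod_{l\ne j}|y_j-y_l|},\qquad s_i=\frac{\prod_l|x_i-y_l|}{\prod_{k\ne i}|x_i-x_k|},
\]
\[
A=\max_jr_je^{\psi(y_j)},\qquad B=\max_is_ie^{-\psi(x_i)} .
\]

\begin{lemma}\label{swap}
Assume that $\nu$ has no atoms. Let $(x_i)$ and $(y_j)$ be independent gases \eqref{sphere} with reference measures $e^{\beta\psi}\nu$ and $\nu$. Then $\E(AB)^\beta\le N^2$.
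\end{lemma}

\begin{proof}
Exchanging $x_i$ and $y_j$ preserves $\nu^{\otimes2N}$ and multiplies the joint density by
\[
\Big(\frac{r_js_i\,e^{\psi(y_j)-\psi(x_i)}}{|x_i-y_j|^2}\Big)^\beta .
\]
This ratio therefore has expectation $1$. Use $|x_i-y_j|\le1$ and sum over $i,j$.
\end{proof}

The next statement is deterministic. It requires no separation between the points.

\begin{proposition}\label{det}
For every $\Lambda\ge N+\|\nabla^2\psi\|_\infty$,
\[
\sum_i\psi(x_i)-\sum_j\psi(y_j)\le\frac{\D(\psi)}{2\pi}+C\|\nabla^2\psi\|_1\big(\log\Lambda+\log_+(AB)\big)+\frac C{\Lambda^2}.
\]
\end{proposition}

\begin{proof}
By \eqref{metric} there is a meromorphic function $R$ on $\s$ with
\[
|R(z)|=\sqrt{B/A}\,\prod_{i}\frac{|z-x_i|}{|z-y_i|}.
\]
Put $v=\log|R|+\psi$ and $a=\sqrt{AB}$. By \eqref{green},
\begin{equation}\label{split}
\sum_i\psi(x_i)-\sum_j\psi(y_j)=\frac{\D(\psi)}{2\pi}+\frac1{2\pi}\int v\,\nabla^2\psi .
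\end{equation}
We bound $\int v_+\nabla^2\psi$. The same bound for $-\int v_-\nabla^2\psi$ follows on replacing $(R,\psi)$ by $(1/R,-\psi)$, which exchanges the roles of the two configurations.

We first remove the poles. Let $\zeta_j$ be a stereographic coordinate vanishing at $y_j$, so that $|z-y_j|=|\zeta_j|/\sqrt{1+|\zeta_j|^2}$. The polar part of $R$ at $y_j$ is $c_j/\zeta_j$, where $|c_j|e^{\psi(y_j)}\le a$. Fix a smooth function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then
\[
F=R-\sum_j\chi(\Lambda|\zeta_j|)\frac{c_j}{\zeta_j}
\]
is smooth on $\s$. Since $\|\nabla\psi\|_\infty\le C\Lambda$, we have $|\psi-\psi(y_j)|\le C$ on the support of the $j$-th term. With $d$ the distance to the $2N$ points, it follows that
\begin{equation}\label{Fbounds}
e^\psi|F-R|\le CaN/d,\qquad e^\psi|\bar\partial F|\le CaN\Lambda^2 .
\end{equation}

Let $L=(1+a)\Lambda^4$ and $w=\log_+(e^\psi|F|/L)$. This function is Lipschitz, and its support is a compact subset of $\{F\ne0\}$. On that open set the one-form $\im(\mathrm dF/F)$ is smooth and closed, so Stokes' theorem gives
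\[
\int \mathrm dw\wedge\im(\mathrm dF/F)=0 .
\]
On the support of $w$ we have $|\bar\partial F/F|\le C/\Lambda$ by \eqref{Fbounds}. The Cauchy--Riemann equations thus hold there approximately: $\im(\mathrm dF/F)=*\,\mathrm d\log|F|+O(1/\Lambda)$, with $*$ the Hodge star. Therefore
\[
\Big|\int\nabla w\cdot\nabla\log|F|\Big|\le\frac C\Lambda\|\nabla w\|_2 .
\]
Since $\nabla\psi=\nabla w-\nabla\log|F|$ on $\{w>0\}$, we obtain
\begin{equation}\label{key}
\int w\,\nabla^2\psi=-\int\nabla w\cdot\nabla\psi\le-\|\nabla w\|_2^2+\frac C\Lambda\|\nabla w\|_2\le\frac C{\Lambda^2}.
\end{equation}

Finally, \eqref{Fbounds} and the inequality $|\log_+p-\log_+q|\le\log(1+|p-q|)$ give
\[
|w-v_+|\le\log L+\log(1+CaN/d)\le C\big(\log\Lambda+\log_+(AB)\big)+\log\frac1d .
\]
Together with \eqref{logd} and \eqref{key}, this bounds $\int v_+\nabla^2\psi$ by the error terms of the statement.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

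\begin{proof}[Proof of Theorem \ref{main}]
(a) The left side is weakly continuous in $\nu$, because $\s$ is compact and all integrands are continuous. We may therefore assume that $\nu$ has no atoms. For $0<t\le1$ let $\E_t$ refer to the gas with reference measure $e^{tf}\nu$. Take $\psi=tf/\beta$ and $\Lambda_t=(N+\|\nabla^2f\|_\infty/\beta)/t$. Lemma \ref{swap} and Jensen's inequality give $\E\log_+(AB)\le\beta^{-1}\log(1+N^2)$. Taking expectations in Proposition \ref{det} and multiplying by $\beta/t$, we find
\[
\frac{\mathrm d}{\mathrm dt}\log\E\, e^{t(X_f-\E X_f)}=\E_tX_f-\E X_f\le\frac{t\,\D(f)}{2\pi\beta}+C_\beta\big(1+\|\nabla^2f\|_1\log\Lambda_t\big).
\]
Integration over $t\in(0,1]$ proves (a).

(b) By \eqref{metric}, the functions $\Pi$ in the definition of $\Phi$ are the functions $\Pi_p(T(x))=|p(x)|(1+|x|^2)^{-(N-1)/2}$, with $p$ a polynomial of degree less than $N$. The set of $p$ with $\int\Pi_p^\beta d\nu\le1$ is compact. Choose $p_1,\dots,p_N$ in it whose coefficients have a determinant of maximal modulus. By Cramer's rule, every element of the set is a combination of the $p_k$ with coefficients of modulus at most $1$. Hence
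\[
\Phi\le\sum_k\Pi_{p_k},\qquad\int\Phi^\beta d\nu\le N^{\beta+1}.
\]
Let $P(z)=\prod_k|z-z_k|$, $P_i(z)=\prod_{k\ne i}|z-z_k|$ and $n_i=(\int P_i^\beta d\nu)^{1/\beta}$. Define
\[
e^\xi=\min_in_i,\qquad e^Y=\sum_i\frac{n_i\Phi(z_i)}{P_i(z_i)} .
\]
From $P\le P_i\le n_i\Phi$ we get $P\le e^\xi\Phi$ and $Y\ge0$. Lagrange interpolation gives the opposite bound
\[
\Phi(z)\le\sum_i\Phi(z_i)\frac{P_i(z)}{P_i(z_i)}\le\frac{e^{Y-\xi}P(z)}{\min_i|z-z_i|}.
\]
Given the other particles, $z_i$ has law $(P_i/n_i)^\beta\nu$. So each term of $e^Y$ has $\beta$-th moment at most $\int\Phi^\beta d\nu$, and $\E e^{\beta Y}\le N^{2\beta+2}$. Markov's inequality concludes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $s\le2N\|f\|_\infty$. Apply (a) and Markov's inequality to $\pm tf$, with $t=2\pi\beta s/\D(f)=O(N)$. This gives the tail bound, and the variance bound follows. The last assertion follows from (b), \eqref{green}, and \eqref{logd} with $\Lambda=N$.
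\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{lower}

We place particles on about $\log N$ parallel rows of sites, at half filling. At low temperature each row occupies mostly its odd sites or mostly its even sites. The rows zigzag slightly, so these two states carry opposite transverse dipole moments. The dipoles of different rows align. The field they create is not screened, because moving a charge between rows costs an energy of order $\log N$.

\subsection{A spin system}

Let $\delta,\kappa>0$ be small absolute constants, to be chosen, and let $\gamma=\beta/4$. The constants $c,C$ do not depend on them. Let $M$ be an even integer, large in terms of $\delta,\kappa,\gamma$. Put $m=2^M$, and let $K$ be an even integer in $[\kappa M/2,\kappa M]$. Our sites are
\[
p_{j,a}=\frac am+\mathrm i\Big(\frac jK+(-1)^{a+j+1}\frac\delta m\Big),\qquad1\le j\le K,\quad1\le a\le m .
\]
Let $\Q$ be the law on spins $\sigma_p=\pm1$ with $\sum_p\sigma_p=0$ which is proportional to $\prod_{\{p,p'\}}|p-p'|^{\gamma\sigma_p\sigma_{p'}}$, the product running over pairs of distinct sites.

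\begin{proposition}\label{polar}
For suitable $\delta,\kappa$ and all large enough $\gamma$,
\[
\lim_{M\to\infty}\Q\Big(\Big|\sum_p\sigma_p\im p\Big|\ge\delta K/2\Big)=1 .
\]
\end{proposition}

Write $G(z)=-\log|z|$ and $\langle\rho,\rho'\rangle=\iint G(z-w)\rho(dz)\rho'(dw)$. On smooth compactly supported densities of total mass zero this is a scalar product, whose norm satisfies
\begin{equation}\label{div}
\|\operatorname{div}P\|^2\le2\pi\int|P|^2 .
\end{equation}
Fix a smooth radial probability density $\chi_1$ supported in $\{|z|\le1/10\}$, and let $\chi=K^2\chi_1(K\cdot)$. By Newton's theorem,
\[
g(|z|):=(G-G*\chi*\chi)(z)=\int\log_+\frac{|w|}{|z|}\,(\chi*\chi)(w)\,dw .
\]
So $g(r)=0$ for $r\ge1/(5K)$, $|g'(r)|\le1/r$, $0\le g''(r)\le C/r^2$, and $g''(r)\ge c/r^2$ for $r\le c/K$. In particular, different rows do not interact through $g$. Let $\Q_0$ be the law on $\{\pm1\}^m$ proportional to $e^{-\gamma H_0}$, where
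\[
H_0(\sigma)=\sum_{a<b}\sigma_a\sigma_b\,g(|p_{1,a}-p_{1,b}|).
\]
Then $\Q$ is obtained by restricting $\Q_0^{\otimes K}$ to neutral configurations and weighting it by $e^{-\gamma H_1}$, where
\[
H_1(\sigma)=\tfrac12\|\rho\|^2\ge0,\qquad\rho=\chi*\sum_p\sigma_p\delta_p .
\]

\subsection{A Peierls estimate for one row}

In this subsection intervals consist of integers, and $|I|$ is the number of sites of $I$. Extend $\sigma\in\{\pm1\}^m$ by zero to $\Z$, and set
\[
S_a=\sum_{b\le a}\sigma_b,\qquad h_a=\tfrac12(S_{a-1}+S_a),\qquad\omega_{ab}=(S_a-S_b)^2-\mathbf 1_{\{S_a-S_b\text{ odd}\}}\ge0 .
\]
The height $h$ is a half-integer on $[1,m]$. It equals $0$ to the left of this interval and the even integer $S_m$ to the right. The parity of $S_a-S_b$ does not depend on $\sigma$, and $\omega_{a,a+1}=0$. Two summations by parts therefore give
\begin{equation}\label{H0}
H_0(\sigma)=\frac12\sum_{\substack{a,b\in\Z\\ b-a\ge2}}J(b-a)\,\omega_{ab}+\sum_{a<b}J'(b-a)\sigma_a\sigma_b+\text{const}.
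\end{equation}
Here $J(r)=g(\frac{r+1}m)-2g(\frac rm)+g(\frac{r-1}m)$, while $J'$ accounts for the zigzag and satisfies $|J'(r)|\le C\delta^2/r^2$. We have $0\le J(r)\le C/r^2$, $J(r)=0$ for $r>m$, and $J(r)\ge c/r^2$ for $r\le5\sqrt m$.

For a dyadic subinterval $B$ of $[1,m]$, let
\[
B^*=\{a\in\Z:\dist(a,B)\le2|B|\},\qquad e(B)=|B|^{-2}\sum_{a<b\text{ in }B^*}\omega_{ab}.
\]
Given $\theta\in\Z$, call $x\in[1,m]$ a \emph{$\theta$-wall of order $k$} if, for each $0\le j\le k$, at least $4^{j-1}$ pairs of sites $a,b$ within distance $2^j$ of $x$ satisfy $h_a<\theta<h_b$.

\begin{lemma}\label{wall}
\begin{itemize}
\item[{\rm(a)}] Suppose that $h\ne\theta$ on an interval $I$, and that $I$ contains two intervals of length $2^k$, with $h>\theta$ on at least half of one and $h<\theta$ on at least half of the other. Then $I$ contains a $\theta$-wall of order $k$.
\item[{\rm(b)}] If $|B|\le2^k$ and $B$ contains $\theta$-walls of order $k$ for $D$ distinct values of $\theta$, then $e(B)\ge cD$.
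\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $k\ge1$. Sliding one interval towards the other, we find an interval $I_k$ of length $2^k$ with $h>\theta$ on exactly half of it. Repeat with the two halves of $I_k$, and so on. We obtain balanced intervals $I_k\supset\dots\supset I_1$ with $|I_j|=2^j$. If $k=0$, take for $I_1$ any two adjacent sites of $I$ on opposite sides of $\theta$. In both cases one site of $I_1$ lies in $[1,m]$, and it is a wall.

(b) Suppose $D'$ integers lie strictly between $h_a$ and $h_b$, with $D'\ge1$. Then $|S_{a'}-S_{b'}|=D'+1$ for some $a'\in\{a-1,a\}$ and $b'\in\{b-1,b\}$, so $\omega_{a'b'}\ge D'$. Sum over the pairs $a,b$ within distance $|B|$ of $B$.
\end{proof}

For a set $\Gamma=\{1=x_0<\dots<x_n=m\}$, let $\T(\Gamma)$ be the family of dyadic intervals meeting $\Gamma$, and put
\[
E(\Gamma)=\sum_{B\in\T(\Gamma),\ |B|\le\sqrt m}e(B),\qquad L(\Gamma)=\sum_{i=1}^n\big(1+\log_2(x_i-x_{i-1})\big).
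\]
We have $|\Gamma|\le2L(\Gamma)$ and $M\le L(\Gamma)\le(M+1)|\Gamma|$. At most $2+\sum_i\min(2,2^{-k}(x_i-x_{i-1}))$ dyadic intervals of length $2^k$ meet $\Gamma$, so $|\T(\Gamma)|\le CL(\Gamma)$.

From now on $\Gamma=\Gamma(\sigma)$ is a \emph{maximizer} of $E(\Gamma)-\delta L(\Gamma)$, chosen so that $\Gamma(-\sigma)=\Gamma(\sigma)$. A \emph{gap} is a maximal interval of $[1,m]\setminus\Gamma$. Maximality forces $h$ to be almost constant on each gap.

\begin{lemma}\label{sparse}
There is $u:[1,m]\to\Z+\frac12$, constant on each gap and equal to $h$ on $\Gamma$, such that $\phi=h-u$, extended by zero, satisfies
\[
\sum_{a\in I}\phi_a^2\le\varepsilon|I|\quad\text{for every interval $I$ meeting $\Gamma$},\qquad\text{where }\varepsilon=2^{-c/\delta}.
\]
\end{lemma}

\begin{proof}
On gaps with one site take $u=h$. In any other gap, call \emph{window} an interval $W$ whose length is a power of $2$, at least $2$, with $|W|/2\le\dist(W,\Gamma)\le2|W|$. Medians below are lower medians of $h$. Bisect a window $W$ repeatedly, and let $n_k$ count the resulting intervals of length $2^{k+1}$ whose halves have different medians.

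Each of these $n_k$ intervals contains a wall of order $k$, by Lemma \ref{wall} (a). Add these walls to $\Gamma$. A dyadic interval of length at most $2^k$ containing one of them is disjoint from the original $\Gamma$ and contains at most two of them. As $k\le M$, Lemma \ref{wall} (b) shows that $E$ increases by at least $c(k+1)n_k$. The walls lie within distance $3|W|$ of one end of the gap. By concavity, $L$ thus increases by at most $n_k(1+\log_2(3|W|/n_k))$. Maximality of $\Gamma$ gives
\[
n_k\le6|W|\,2^{-c(k+1)/\delta}.
\]
Let $u_W$ be the median of $W$. If $h_a\ne u_W$, consider the largest bisection interval containing $a$ whose halves have different medians. Its median is $u_W$, and $h$ is $1$-Lipschitz, so its length bounds $|h_a-u_W|$. For small $\delta$ we conclude that
\begin{equation}\label{window}
\sum_{a\in W}(h_a-u_W)^2\le\sum_k8^{k+1}n_k\le2^{-c/\delta}|W| .
\end{equation}

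Now take the windows of lengths $2,4,8,\dots$ at distances $1,2,4,\dots$ from each of the two points of $\Gamma$ bounding the gap, as long as they stay at least that far from the other one. Join the two largest by boundedly many translates. This covers the gap by a chain of windows, with boundedly many of each length, in which consecutive windows share at least a quarter of each. By \eqref{window} they all have the same median, which we take as $u$. The windows of the chain that come within distance $r$ of $\Gamma$ have total length at most $Cr$. Summing \eqref{window} proves the lemma.
\end{proof}

Call a gap \emph{long} if it has at least $\sqrt m$ sites. Consider the numbers $0$, $S_m$, and the values of $u$ on the long gaps. Let $D=D(\sigma)$ be the number of integers strictly between the smallest and the largest of them. Call the row \emph{regular} if $L(\Gamma)\le M^3$.

\begin{lemma}\label{peierls}
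If $\delta$ is small and $\gamma\ge C/\delta$, then for all $k\ge1$
\[
\Q_0(D\ge k)\le e^{-c\gamma kM},\qquad\Q_0(\text{not regular})\le e^{-c\gamma\delta M^3}.
\]
\end{lemma}

\begin{proof}
Let $v_a=(-1)^{u_a-1/2}$ and $\sigma'_a=v_a\sigma_a$. We claim that for $1\le a\le m$
\begin{equation}\label{surgery}
S'_b=\tfrac12+v_a(S_b-u_a),\qquad b\in\{a-1,a\}.
\end{equation}
The right side has the correct increment $\sigma_a'$, so we only have to check that it vanishes at $b=0$ and that the formulas from $a$ and $a+1$ agree at $b=a$. If $\phi_a=0$, the right side is the element of $\{0,1\}$ with the parity of $b$. The integer-valued function $\phi$ vanishes on $\Gamma$ and next to $\Gamma$, by Lemma \ref{sparse}. Hence $\phi_1=\phi_m=0$, and $\phi_a=\phi_{a+1}=0$ whenever $u_a\ne u_{a+1}$. This proves \eqref{surgery} and shows that $S'_m=0$. In particular $S'_a$ is within $|\phi_a|$ of $\{0,1\}$ for all $a\in\Z$. So $\omega'_{ab}\le C(\phi_a^2+\phi_b^2)$, and the local energies of $\sigma'$ satisfy $e'(B)\le C\varepsilon$ for $B\in\T(\Gamma)$.

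Let $w_{ab}$ be the sum of $|B|^{-2}$ over the $B\in\T(\Gamma)$ with $a,b\in B^*$. Let $\tilde w_{ab}\le w_{ab}$ be the same sum restricted to $|B|\le\sqrt m$. Note that $\sum_{a<b}w_{ab}\le CL(\Gamma)$. If $[a,b]$ does not meet $\Gamma$, the corresponding terms of \eqref{H0} are the same for $\sigma$ and $\sigma'$. If it does, then
\[
c\,\tilde w_{ab}\le J(b-a)\le Cw_{ab}\quad(b-a\ge2),\qquad|J'(b-a)|\le C\delta^2w_{ab}\quad(b-a\le m).
\]
In both cases $J(b-a)(\omega_{ab}-\omega'_{ab})\ge c\,\tilde w_{ab}\omega_{ab}-Cw_{ab}\omega'_{ab}$. Summing, we get for small $\delta$
\begin{align*}
H_0(\sigma)-H_0(\sigma')&\ge cE(\Gamma)-C(\varepsilon+\delta^2)L(\Gamma)\\
&\ge c\big(E(\Gamma)-\delta L(\Gamma)\big)+\tfrac12c\,\delta L(\Gamma).
\end{align*}

Each long gap contains an interval of length $\sqrt m$ on at least half of which $h=u$. Outside $[1,m]$ we have $h=0$ or $h=S_m$. By Lemma \ref{wall} (a), each of the $D$ integers $\theta$ therefore has a $\theta$-wall of order $M/2$. Compare $\Gamma$ with the set formed by these walls and $1,m$. Lemma \ref{wall} (b) gives
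\[
E(\Gamma)-\delta L(\Gamma)\ge cDM-\delta(D+2)(M+1).
\]
Consequently
\[
H_0(\sigma)-H_0(\sigma')\ge\lambda+c\,\delta L(\Gamma),
\]
with $\lambda=ckM$ if $D\ge k\ge1$, and with $\lambda=c\,\delta M^3$ if the row is not regular.

The configuration $\sigma$ is determined by $\sigma'$ and $v$. Given $\Gamma$, there are at most $4^{|\Gamma|}\le16^{L(\Gamma)}$ choices of $v$. So for $\gamma\ge C/\delta$ the probability of either event is at most
\[
e^{-\gamma\lambda}\sum_\Gamma8^{-L(\Gamma)}\le e^{-\gamma\lambda}\sum_{n\ge1}\Big(\sum_{r\ge1}(2r)^{-3}\Big)^n\le e^{-\gamma\lambda}.\qedhere
\]
\end{proof}

In a regular row, at most $CM^3\sqrt m$ sites lie outside the long gaps. Also $|u|\le CM^3$, since $u$ changes only next to $\Gamma$ and by at most $1$ at each step. With Lemma \ref{sparse} this gives
\begin{equation}\label{dirty}
S_m^2+\frac1m\sum_{a=1}^mS_a^2\le C(D+1)^2 .
\end{equation}
Call a row \emph{clean} if it is regular and $D=0$. Then $S_m=0$, and $u$ has the same value $\tau/2$ on all long gaps, with $\tau=\pm1$. Hence
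\begin{equation}\label{clean}
\frac1m\sum_{a=1}^m\big(S_a-\tau\mathbf 1_{\{a\text{ odd}\}}\big)^2\le C\varepsilon .
\end{equation}
By symmetry and Lemma \ref{peierls}, a row is clean with a prescribed $\tau$ with $\Q_0$-probability at least $1/3$.

\subsection{Alignment of the rows}

\begin{proof}[Proof of Proposition \ref{polar}]
Let $\ell_j$ be the length measure on the segment $[0,1]+\mathrm ij/K$, and let
\[
\cc_j=\chi*(\delta_{\mathrm ij/K}-\delta_{1+\mathrm ij/K}),\qquad\dd_j=-\partial_y(\chi*\ell_j).
\]
The reflection $x\mapsto1-x$ shows that $\langle\cc_j,\dd_l\rangle=0$. The norm $\|\dd_j\|$ does not depend on $j$, and $\|\dd_j\|^2\le CK$ by \eqref{div}. For $j\ne l$, harmonicity of $G$ gives
\[
\langle\dd_j,\dd_l\rangle=\int_0^1\!\!\int_0^1\partial_x^2G\Big(x-x'+\mathrm i\frac{j-l}K\Big)dx\,dx'=-\log\Big(1+\frac{K^2}{(j-l)^2}\Big)\le-\log2 .
\]
For $t\in\{0,\pm1\}^K$ write $\dd(t)=\sum_jt_j\dd_j$, and let $\mathbf1=(1,\dots,1)$. Then $\|\dd(t)\|\le CK$ by \eqref{div}, and
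\begin{equation}\label{ferro}
\|\dd(t)\|^2-\|\dd(\mathbf1)\|^2\ge\Big(K^2-\big(\textstyle\sum_jt_j\big)^2\Big)\log2-CK\,\#\{j:t_j=0\}.
\end{equation}
Pairing consecutive terms and using \eqref{div} also gives $\|\sum_j(-1)^j\cc_j\|^2\le CK$.

Consider a neutral configuration whose rows are all regular. Write $\rho=\sum_j\rho_j$ according to the rows, and let $k=\sum_jD_j$. Put $t_j=(-1)^j\tau_j$ if row $j$ is clean, and $t_j=0$ otherwise.

For the alternating row $\sigma_a=(-1)^{a+1}$, Taylor's formula gives $\rho_j=\frac12\cc_j+(-1)^j\delta\,\dd_j+O(K^4/m)$ uniformly. A clean row differs from $\tau_j$ times the alternating one by
\[
\chi*\sum_{a<m}\big(S_a-\tau_j\mathbf 1_{\{a\text{ odd}\}}\big)(\delta_{p_{j,a}}-\delta_{p_{j,a+1}}).
\]
This is the divergence of a field $P_j$, obtained by convolving with $\chi$ a vector measure carried by the zigzag line. By \eqref{clean} and the Cauchy--Schwarz inequality, $\int|P_j|^2\le C\varepsilon K$. The $P_j$ have disjoint supports, so \eqref{div} yields
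\begin{equation}\label{approx}
\Big\|\sum_{j\text{ clean}}\big(\rho_j-\tfrac12\tau_j\cc_j\big)-\delta\,\dd(t)\Big\|\le C\sqrt\varepsilon\,K .
\end{equation}
When $t=\mathbf1$, it follows that $2H_1\le\delta^2\|\dd(\mathbf1)\|^2+C\sqrt\varepsilon K^2$. Configurations with $t=\mathbf 1$ are automatically neutral. The normalization of $\Q$ with respect to $\Q_0^{\otimes K}$ is therefore at least
\begin{equation}\label{norm}
3^{-K}\exp\Big(-\frac\gamma2\delta^2\|\dd(\mathbf1)\|^2-C\gamma\sqrt\varepsilon K^2\Big).
\end{equation}
Since $H_1\ge0$, Lemma \ref{peierls} now shows that all rows are regular with $\Q$-probability tending to $1$.

We next bound $H_1$ from below. If row $j$ is regular but not clean, then $\langle\rho_j,\dd(t)\rangle=\sum_a\sigma_aF(p_{j,a})$ with $F=G*\chi*\dd(t)$. Near this row, $F$ is a signed sum of the angles subtended by some of the other segments. Thus $|F|\le\pi K$ and
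\[
|\nabla F(z)|\le\sum_{l\ne j}\Big(\frac1{|z-\mathrm il/K|}+\frac1{|z-1-\mathrm il/K|}\Big).
\]
The $L^2$ norm of $\nabla F$ along the zigzag line is then at most $C\sum_{l\ne j}(K/|j-l|)^{1/2}\le CK$. Summation by parts and \eqref{dirty} give $|\langle\rho_j,\dd(t)\rangle|\le CKD_j$. Combining this with \eqref{ferro} and \eqref{approx}, we find
\begin{align}
2H_1&\ge2\delta\langle\rho,\dd(t)\rangle-\delta^2\|\dd(t)\|^2\notag\\
&\ge\delta^2\|\dd(\mathbf1)\|^2+c\,\delta^2\Big(K^2-\big(\textstyle\sum_jt_j\big)^2\Big)-C\sqrt\varepsilon K^2-CKk .\label{H1}
\end{align}

By Lemma \ref{peierls}, the event $\sum_jD_j=k$ has $\Q_0^{\otimes K}$-probability at most $2^{K+k}e^{-c\gamma kM}$. Choose $\kappa$ so small that this absorbs the term $CKk$ of \eqref{H1}. With \eqref{norm}, we obtain for $s\ge0$
\[
\Q\Big(\text{all rows regular},\ \textstyle\sum_jD_j=k,\ K^2-\big(\sum_jt_j\big)^2\ge s\Big)\le e^{-c\gamma kM-c\gamma\delta^2s+C\gamma\sqrt\varepsilon K^2}.
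\]
Since $\varepsilon=2^{-c/\delta}$, we may fix $\delta$ so that $\sqrt\varepsilon/\delta^2$ is as small as we like. Then, with probability tending to $1$, we have $k\le C\sqrt\varepsilon K$ and $|\sum_jt_j|\ge\frac34K$. Finally, by \eqref{dirty} and \eqref{clean},
\[
\sum_p\sigma_p\im p=\sum_j\frac jKS_m^{(j)}+\frac\delta m\sum_{j,a}(-1)^{a+j+1}\sigma_{p_{j,a}}=\delta\sum_jt_j+O(\varepsilon K+k),
\]
where $S^{(j)}_m$ is the total spin of row $j$. The proposition follows.
\end{proof}

\subsection{Construction of the potential}

Fix $\beta\ge8$ large enough for Proposition \ref{polar}. In this subsection constants may depend on $\beta$. Let $n=Km$, $n^5\le N\le2n^5$ and $r=e^{-\sqrt N}$. Consider a finite set of sites in the disc $\{|x|<5\}$, at mutual distances at least $N^{-2}$. We assume that it consists of a translate of the array $(p_{j,a})$, with charges $q_p=\frac12$, and of $N-n/2$ further sites, with charges $q_p=1$. Define
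\begin{equation}\label{VN}
V(x)=\frac\beta N\sum_pq_p\log\max(|x-p|,r)+(|x|^2-100)_+ .
\end{equation}

\begin{lemma}\label{freeze}
For the gas \eqref{plane} on $\C$ with potential \eqref{VN}, the following holds outside an event of probability $O(e^{-c\sqrt N})$: the particles lie within $\sqrt r$ of $N$ distinct sites, which include all sites of charge $1$. Put $\sigma_p=1$ on the occupied sites of the array and $\sigma_p=-1$ on the others. The conditional law of $\sigma$ then has density $1+O(e^{-c\sqrt N})$ with respect to $\Q$.
\end{lemma}

\begin{proof}
Let $\lambda_t$ be the uniform law on the circle $\{|x|=t\}$. Put $s=N^{-2}/10$, $G_s=G*\lambda_s*\lambda_s$ and $g_s=G-G_s$. Then $G_s$ is $1/s$-Lipschitz, and $\log_+(s/|x|)\le g_s(x)\le\log_+(2s/|x|)$. The density of the gas is proportional to
\[
e^{-\beta H}\prod_{i<k}e^{-\beta g_s(x_i-x_k)}\prod_i\Big(e^{-N(|x_i|^2-100)_+}\prod_pa_p(x_i)\Big),
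\]
where $a_p(x)=\exp(\beta q_p\,g_s*\lambda_r(x-p))$ and
\[
H=\tfrac12\iint G_s(x-y)\,\mu(dx)\mu(dy),\qquad\mu=\sum_i\delta_{x_i}-\sum_pq_p\,\delta_p*\lambda_r .
\]
We have $H\ge0$ because $\mu$ has total mass zero.

The discs of radius $3s$ around the sites are disjoint. The function $a_p$ equals $1$ outside the disc around $p$, and is comparable to $(s/\max(|x-p|,r))^{\beta q_p}$ inside it. Its integral $I_{q_p}$ over this disc is comparable to $r^2(s/r)^{\beta q_p}$. So $I_{1/2}\ge1/r$ and $I_1/I_{1/2}\ge1/r$. Only a fraction $O(r)$ of $I_{q_p}$ comes from $|x-p|>\sqrt r$.

In each occupied disc, call \emph{leader} the particle nearest to the center. For any other particle $x$ of that disc, $a_p(x)e^{-\beta g_s(x-\text{leader})}\le C$. Bound $e^{-\beta H}$ and all remaining pair factors by $1$, and let $w=N!\,I_1^{N-n/2}I_{1/2}^{n/2}$. The configurations with $i$ empty discs of charge $1$ and $k$ particles that are not leaders have total weight at most
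\[
N!\,N^i2^n\,I_1^{N-n/2-i}I_{1/2}^{n/2+i-k}C^k\le w\,2^n(Nr)^i(Cr)^k .
\]
Adding the configurations with $i=k=0$ in which some particle is farther than $\sqrt r$ from its site, we see that the exceptional event has weight at most $Cw2^nNr$.

Outside this event the pair factors equal $1$, and
\[
H=\frac14\sum_{\{p,p'\}}\sigma_p\sigma_{p'}G(p-p')+\frac n8G_s(0)+O(N^4\sqrt r),
\]
the sum running over the array. This identifies the conditional law of $\sigma$. It also shows that $H=O(n^2\log N)=o(\sqrt N)$. The total weight is thus at least $we^{-o(\sqrt N)}$, which gives the bound on the exceptional probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\mathcal V$ be the class of potentials
\[
\beta\int\log|x-y|\,\varrho(dy)+(|x|^2-100)_+ ,
\]
where $\varrho$ is a finite convex combination, with rational weights, of uniform laws on disjoint circles in $\{|x|<5\}$. We claim that each element of $\mathcal V$ is a uniform limit, as $M\to\infty$, of potentials \eqref{VN} that again belong to $\mathcal V$.

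Indeed, choose $N\in[n^5,2n^5]$ so that $N-n/2$ times each weight is an integer. Put that many equally spaced sites of charge $1$ on each circle. For large $M$ they are $N^{-2}$-separated. Translate the array by a vector of the unit disc so that it stays at distance at least $N^{-2}$ from them. This is possible because the forbidden vectors have area at most $\pi nN^{-3}$. For the $k$-th roots of unity $p$, the identity $\prod_p(x-p)=x^k-1$ gives, uniformly in $x$,
\[
\frac1k\sum_p\log\max(|x-p|,r)=\log_+|x|+O\Big(\frac{\log(k/r)}k\Big).
\]
After scaling this applies to each circle, with $k$ proportional to $N$. Giving the mass $n/(2N)$ to the array changes the potential by $O(nN^{-1}\log(1/r))=o(1)$. This proves the claim.

We may thus choose inductively potentials $V_k$ of the form \eqref{VN}, with particle numbers $N_k\to\infty$, converging uniformly to a continuous $V$ so fast that $\|V-V_k\|_\infty\le e^{-N_k}$. For $N=N_k$, the densities of the gases with potentials $V$ and $V_k$ have ratio $1+O(N^2e^{-N})$. So Lemma \ref{freeze} holds for $V$.

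Let $f\in C_c^\infty(\C)$ equal $\im x$ on $\{|x|\le6\}$. Outside the exceptional event,
\[
X_f=b_N+\tfrac12\sum_p\sigma_p\im p+o(1)
\]
with $b_N$ deterministic. By neutrality, the sum is not affected by the translation of the array. Since $\Q$ is invariant under $\sigma\mapsto-\sigma$ and $|X_f|\le CN$, we have $\E X_f=b_N+o(1)$. Proposition \ref{polar} gives $|X_f-\E X_f|\ge\delta K/4-o(1)$ with probability tending to $1$. As $K\ge\kappa M/2$ and $\log N\le4M$, the theorem follows.
\end{proof}

\section{Generalizations}\label{gen}

\subsection{Concerning the scale of the test function}

Both $\D(f)$ and $\|\nabla^2f\|_1$ are conformally invariant, and $\|\nabla^2f\|_\infty$ enters Theorem \ref{main} (a) only through its logarithm. Let $f\in C^2_c(\C)$, $x_0\in\C$ and $a>0$. The proof of Corollary \ref{cor} then gives the same tail and variance bounds for $f((x-x_0)/\ell)$, uniformly in $N^{-a}\le\ell\le1$, with $C=C(\beta,f,x_0,a)$. The gas is thus rigid up to $O(\log N)$ on every polynomial scale, including near edges and singular points of any kind.

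\subsection{Concerning the temperature and the regularity}

Our value of $\beta_0$ is large, and we do not determine the range of $\beta$ for which the logarithm is necessary. The potential of Theorem \ref{sharp} is only shown to be continuous, and the least regularity that restores bounded fluctuations is not identified here. The polarization is induced by the fine structure of this potential. It says nothing about the conjectured crystallization of the gas in a smooth potential.

\end{document}
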